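# Universal dynamics for generic holomorphic maps tangent to the identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study holomorphic maps of $\mathbb C^2$ tangent to the identity whose quadratic part has three characteristic directions, all with residue of positive real part. We first show that, for a dense set of quadratic parts, the associated meromorphic connection on $\mathbb P^1(\mathbb C)$ has two saddle connections meeting at a straight angle, and that a perturbation can destroy this alignment. We then use such pairs, together with the splitting of the parabolic curves, to create any number of homoclinic tangencies arbitrarily close to the origin. As a consequence, a generic map in this open class is universal: in every neighbourhood of the origin, its first return maps approximate all automorphisms of $\mathbb C^2$ with constant Jacobian. In particular, it has infinitely many attracting cycles converging to the origin.

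## 0. Introduction

In this paper we shall show that a holomorphic map of $\mathbb C^2$ tangent to the identity can contain, in every neighbourhood of its fixed point, approximate copies of all polynomial automorphisms of $\mathbb C^2$. This is in fact the generic behaviour in an explicit open set of maps.

In one variable, the Leau–Fatou flower theorem describes all orbits near a fixed point tangent to the identity, and Camacho [C] proved that the time-1 maps of the fields $z^{\nu+1}\partial/\partial z$ are the only topological models. Finding a comparable description in two variables is a central problem of local holomorphic dynamics (see [A2]). Écalle [É], Hakim [H1, H2] and Abate [A1] constructed parabolic curves and parabolic domains, and [L] surveys later work on stable sets. López-Hernanz and Rosas [LR] proved a flower theorem for a class of maps with curves of fixed points.

Abate and Tovena [AT] approached the problem through the real flow of the leading homogeneous term. They identified it with the geodesic flow of a meromorphic connection, and formulated the conjecture that its time-1 map is a topological model for a generic germ. For recent results on geodesics and spiralling domains see [BR], [BT] and [K].

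To state our results, let $\mathbb B_r\subset\mathbb C^2$ be the ball of radius $r$ centered at the origin $O$. Consider the affine Banach space of bounded holomorphic maps $f\colon\mathbb B_1\to\mathbb C^2$ of the form
$$f(z)=z+Q(z)+O(\|z\|^3),$$
with $Q$ homogeneous quadratic. A generic $Q$ has three non-degenerate characteristic directions, whose residues $\rho_1,\rho_2,\rho_3$, in the sense of [AT], add up to $1$. A direction with $\operatorname{Re}\rho_j<0$ attracts an open set of orbits [H2]. We shall deal with the open set
$$\mathcal W=\{f\mid \operatorname{Re}\rho_j>0\text{ for }j=1,2,3\}$$
where this does not happen. It contains, for instance, $(x+y^2,y+x^2)$. Among generic quadratic maps, this is the case about which the analysis of [AT, Section 9] says least.

**Definition 0.1:** Let $U$ be an open neighbourhood of $O$, and let $0<R<R'$. A map $G\colon\overline{\mathbb B}_R\to\mathbb B_{R'}$ is a *renormalization of $f$ in $U$* if there are $N\ge1$ and an injective holomorphic map $\Psi$, from a neighbourhood of $\overline{\mathbb B}_{R'}$ into $U\setminus\{O\}$, such that
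$$f^j\bigl(\Psi(\overline{\mathbb B}_R)\bigr)\subset U\setminus\Psi(\overline{\mathbb B}_{R'})\ \text{ for }0<j<N,\qquad f^N\circ\Psi=\Psi\circ G\ \text{ on }\overline{\mathbb B}_R.$$
We say that $f$ is *universal* if, for every $U$ and every $R$, each holomorphic automorphism of $\mathbb C^2$ with constant Jacobian determinant is a uniform limit on $\overline{\mathbb B}_R$ of renormalizations of $f$ in $U$.

**Theorem 0.1:** *The universal maps form a residual subset of $\mathcal W$.*

Thus any phenomenon that occurs on a bounded set for some complex Hénon map, and survives small perturbations, occurs for iterates of a generic $f\in\mathcal W$ arbitrarily close to the origin. For instance:

**Corollary 0.2:** *Let $f\in\mathcal W$ be universal. Then:*

(i) *for every neighbourhood $U$ of $O$, the pairs of multipliers of the cycles contained in $U$ are dense in $\mathbb C^2$; in particular, $f$ has infinitely many attracting cycles and infinitely many repelling cycles converging to $O$;*

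(ii) *$f$ is not locally topologically conjugate to the time-1 map of any vector field vanishing at $O$.*

Cycles accumulating at the origin were found in [AT, Corollaries 7.3 and 8.5] for special quadratic parts. They lie on periodic integral curves, and so are never attracting.

Universal dynamics was introduced for real diffeomorphisms by Bonatti and Díaz [BD] and by Turaev [T1]. It is known to arise from homoclinic tangencies of saddles (see [GTS] and [T2]). In the holomorphic setting, Buzzard [B] found locally generic maps with infinitely many sinks; see [DL] and [D] for complex homoclinic tangencies. We know of no previous universality result for generic germs tangent to the identity. Here we have no saddle or tangency to start from. Both the recurrence and the tangencies must be produced in an arbitrarily small ball, by perturbations that are small on a fixed one.

The proof has three ingredients. The first concerns the geodesics of [AT] (see Theorem 1.4):

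**Theorem 0.3:** *For a dense set of residues with positive real parts, the connection associated to $Q$ has two consecutive saddle connections forming an angle $\pi$, and this fails for suitable arbitrarily close residues.*

The second ingredient is invisible in the homogeneous model. Each characteristic direction carries an attracting and a repelling parabolic curve, which in general differ by an exponentially small amount. This Stokes phenomenon goes back to [É]; see [GS] for the Hénon map. It allows an orbit on a repelling curve to leave along any saddle connection, and then to land on an attracting curve. We shall follow such an orbit while the residues cross an alignment. If no tangency occurred, a positive harmonic function would have to vanish. This gives (see Theorem 4.3):

**Theorem 0.4:** *For every $r>0$ and $m\ge1$, a dense set of maps in $\mathcal W$ has $m$ distinct orbits in $\mathbb B_r$ along which a repelling and an attracting parabolic curve are quadratically tangent.*

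The third ingredient is a rescaling of the return map along $m$ tangencies to a composition of $m$ Hénon maps. This idea, and the use of Shilnikov's cross form, are taken from [GTS] and [T2]. In our case the origin plays the role of the saddle, and the three complex residues let us prescribe all the coefficients of the Hénon maps.

The plan is the following. In Section 1 we shall study saddle connections, and in Section 2 parabolic curves and their splitting. Section 3 describes the orbits that follow a saddle connection. Tangencies are constructed in Section 4, and Section 5 contains the proofs of Theorem 0.1 and Corollary 0.2.

## 1. Saddle connections

Let $Q$ be the quadratic part of a map in $\mathcal W$, seen as a vector field. After a linear change of coordinates (see [AT, Section 9]), its characteristic directions are $p_1=[1:0]$, $p_2=[0:1]$, $p_3=[1:1]$, and $Q$ is
$$Q_\rho=\bigl(-\rho_1x^2+(1-\rho_2)xy\bigr)\frac{\partial}{\partial x}+\bigl((1-\rho_1)xy-\rho_2y^2\bigr)\frac{\partial}{\partial y}.$$
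At most one residue has real part $\ge1/2$. So we can number the directions in such a way that $\rho$ belongs to
$$\mathcal P=\{\rho\in\mathbb C^3\mid \rho_1+\rho_2+\rho_3=1,\ 0<\operatorname{Re}\rho_1,\operatorname{Re}\rho_2<1/2\}.$$
From now on all quadratic parts will be of the form $Q_\rho$ with $\rho\in\mathcal P$. For $p=p_j$ we put $\gamma_p=\gamma_j=1/\rho_j$, so that $\operatorname{Re}\gamma_p>0$.

Put $\zeta=y/x$, and consider the multivalued functions
$$I=x\,\zeta^{\rho_1}(1-\zeta)^{\rho_3},\qquad D=\int_0^\zeta t^{\rho_1-1}(1-t)^{\rho_3-1}\,dt.$$
One computes $Q(I)=0$ and $Q(D)=I$. The branches of $D$ are the charts of an affine structure $S_\rho$ on $\mathbb P^1(\mathbb C)\setminus\{p_1,p_2,p_3\}$. This is the structure defined by the connection of [AT], which has simple poles with residues $\rho_j-1$. Off the characteristic lines a point is determined by $\zeta$ and $Q(\zeta)$. Hence the real integral curves there correspond bijectively to the parametrized geodesics of $S_\rho$.

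Near $\zeta=0$ write $D=\zeta^{\rho_1}d(\zeta)$, with $d$ holomorphic and $d(0)\neq0$. Let $w=D/I$, and let $u$ be a large constant multiple of $\zeta\, d(\zeta)^{\gamma_1}$. The other two directions are treated in the same way. For each characteristic direction $p$ we thus get coordinates $(w,u)\in\mathbb C^*\times\{|u|<2\}$ on a cone around $p$, homogeneous of degrees $-1$ and $0$, in which
$$Q=\frac{\partial}{\partial w}+\frac{\gamma_pu}{w}\frac{\partial}{\partial u}.\tag{1.1}$$
This is the normal form of [AT, Theorem 8.3]. These coordinates locally depend holomorphically on $\rho$, and $u^{1/\gamma_p}$ is an affine chart of $S_\rho$.

For $\eta\ne0$ and small $t>0$, let $Z_p^\pm(\eta,t)$ be the point with coordinates $(\pm t,\eta t^{\gamma_p})$. We continue it in $t$ as an integral curve of $\pm Q$. Homogeneity yields
$$Z_p^\pm(\lambda^{\gamma_p}\eta,t)=\lambda Z_p^\pm(\eta,\lambda t)\qquad(\lambda>0).\tag{1.2}$$

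**Definition 1.1:** A *saddle connection* $e\colon p\to q$ is a geodesic going from the pole $p$ to the pole $q$, possibly with $p=q$. If we parametrize it by $(0,1)$, it lifts to an integral curve
$$Z_p^+(\alpha,t)=Z_q^-(\beta,1-t).$$
The numbers $\alpha=\alpha(e)$ and $\beta=\beta(e)$ are the *labels* of $e$.

Reversing $e$ exchanges its labels. By (1.2), running through $e$ in time $T$ gives
$$Z_p^+(\alpha T^{-\gamma_p},t)=Z_q^-(\beta T^{-\gamma_q},T-t).\tag{1.3}$$

**Lemma 1.1:** *The vectors $\partial_\eta Z_p^+(\alpha,1/2)$ and $\partial_\eta Z_q^-(\beta,1/2)$ are linearly independent. In particular, $e$ has a unique continuation to nearby $\rho$, with holomorphically varying labels.*

*Proof:* Let $z=Z_p^+(\alpha,1/2)$. Differentiating (1.2) at $\lambda=1$, we see that the two vectors are non-zero multiples of $z+Q(z)/2$ and $z-Q(z)/2$. These are independent because $z$ is not on a characteristic line. The implicit function theorem gives the second assertion. ∎

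**Lemma 1.2:** *$S_\rho$ is the union of two Euclidean triangles, depending continuously on $\rho$. Their sides are three saddle connections, joining $p_3$ to $p_1$, to $p_2$ and to itself.*

*Proof:* We use the quadrilateral model (cf. [K]). For $j=1,2$ take the triangle with vertices $0$, $1$ and $e^{2\pi i\rho_j}$. Its angle at $0$ is $2\pi\operatorname{Re}\rho_j\in(0,\pi)$. Identify its two sides through $0$ by multiplication by $e^{2\pi i\rho_j}$. Then glue the remaining sides of the two triangles by a similarity.

We obtain a sphere with three vertices. Near each vertex there is a holomorphic coordinate $u$ such that $u^{\rho'}$ is an affine chart, where $2\pi\operatorname{Re}\rho'>0$ is the total angle. So the structure comes from a meromorphic connection with three simple poles, of residues $\rho'-1$. Two of these residues are $\rho_1-1$ and $\rho_2-1$, and the sum of all three is $-2$. Such a connection is determined by its residues, so the surface is $S_\rho$. ∎

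**Definition 1.2:** The geodesic leaving $q=p_j$ with label $\eta$ has *direction*
$$\operatorname{Im}(\rho_j\log\eta)\in\mathbb R/(2\pi\operatorname{Re}\rho_j)\mathbb Z.$$
A pair of saddle connections $e\colon p\to q$, $e'\colon q\to p'$ is *aligned* if the direction of $e'$ equals the direction of the reverse of $e$, minus $\pi$. An aligned pair is *breakable* if its continuation is not aligned for some arbitrarily close values of $\rho$.

Put $\gamma=\gamma_q$. Two labels have the same direction exactly when their ratio is $T^\gamma$ for some $T>0$. So the pair is aligned if and only if there is $\tau\in(0,1)$ for which
$$M(\omega)=\alpha(e')(1-\tau+\omega)^{-\gamma}-e^{-i\pi\gamma}\beta(e)(\tau-\omega)^{-\gamma}\tag{1.4}$$
vanishes at $\omega=0$. This zero is simple. Keeping $\tau$ fixed, it therefore continues to a holomorphic function $\omega_0$ of the residues. The pair is aligned wherever $\omega_0$ is real. In particular, *$\omega_0$ is not constant if the pair is breakable.*

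**Lemma 1.3:** *Assume that $1$, $\operatorname{Re}\rho_1$ and $\operatorname{Re}\rho_2$ are rationally independent. Then the directions of the saddle connections leaving any given pole are dense.*

*Proof:* Suppose that a closed interval of directions, of length $\delta\in(0,\pi)$, contains none. The corresponding geodesics never meet a vertex, so they all cross the same sequence of triangles. Develop these triangles in the plane, with the pole at $0$. We get triangles $\Delta_1,\Delta_2,\dots$ and a sector $K$ of opening $\delta$. The side $E_j$ common to $\Delta_j$ and $\Delta_{j+1}$ crosses $K$ from one boundary ray to the other. In particular, the diameters of the $\Delta_j$ are bounded below.

By (1.1), a geodesic close to a pole either ends there or moves away from it. So each of our geodesics keeps returning to a fixed compact set $S^0\subset S_\rho$. There is $c>0$ such that each point of $S^0$ in a triangle $\Delta$ is the center of an affine disc of radius $c\operatorname{diam}\Delta$. Hence our geodesics are defined for all positive times, and we have a locally affine projection $\varpi\colon K\setminus\{0\}\to S_\rho$.

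Take points $z_k\to\infty$ on the bisector of $K$ with $\varpi(z_k)\in S^0$, and let $r_k$ be the radii of the discs just mentioned. We have $|z_k|\ge r_k$, because $0$ corresponds to a pole. So $K$ contains the disc $K_k$ of center $z_k$ and radius $r_k\sin(\delta/2)$.

We can assume that the points $\varpi(z_k)$ converge, together with the directions of the projected bisector. Then for $k$ large and $l\gg k$ there is a similarity $h$ such that $\varpi\circ h=\varpi$ near $z_k$, $h(z_k)\in K_l$, and $|\arg h'|<\delta/2$. The part of the bisector beyond $z_k$ and its image under $h$ both lie in $K$, and they project to the same geodesic. Therefore there is $N>0$ such that $h(E_j)=E_{j+N}$ for all large $j$.

Orient the sides $E_j$ from right to left across $K$. Their directions all lie in one open half-circle, so iterating $h$ shows that $h'>0$. On the other hand, $h'$ is a product of integer powers of $e^{2\pi i\rho_1}$ and $e^{2\pi i\rho_2}$. Rational independence then forces $h'=1$. So the sides $E_j,E_{j+N},E_{j+2N},\dots$ all have the same length. This is impossible, since they cross $K$ and tend to infinity. ∎

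**Theorem 1.4:** *The values of $\rho$ for which $S_\rho$ has a breakable aligned pair are dense in $\mathcal P$.*

*Proof:* Suppose that a ball $\mathcal U\subset\mathcal P$ contains no such value.

We first claim that every saddle connection can be continued along every path $\rho(t)$ in $\mathcal U$. This is clear for the sides of the triangulation. Any other saddle connection crosses a finite chain of triangles, which does not change under continuation. Assume that it has been continued for $t<t_0$, and develop the chain. For $t=t_0$ the segment joining the first vertex to the last one still meets all the intermediate closed sides, in order. If it avoids their endpoints, the continuation goes on.

Otherwise the segment splits into saddle connections, with consecutive ones forming an angle $\pi$ inside the chain. Each consecutive pair, or its reverse, is aligned, and by assumption it stays aligned for $t$ close to $t_0$. But then the segment passes through an endpoint of an intermediate side also for $t<t_0$. This contradiction proves the claim.

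Thus the directions of the saddle connections leaving $p_3$, lifted to $\mathbb R$ in all possible ways, form a family of continuous functions $\vartheta$ on $\mathcal U$. The family is invariant under adding $\pm2\pi\operatorname{Re}\rho_3$. If $\vartheta$ and $\vartheta'$ belong to it, then each of the functions
$$\vartheta-\vartheta'\qquad\text{and}\qquad\vartheta-\vartheta'-\pi$$
vanishes everywhere or nowhere. For the first this follows from the uniqueness of the continuation, and for the second from the absence of breakable pairs.

Choose $\rho,\tilde\rho\in\mathcal U$ satisfying the hypothesis of Lemma 1.3, with $\operatorname{Re}\rho_3\ne\operatorname{Re}\tilde\rho_3$. Then $\vartheta(\rho)\mapsto\vartheta(\tilde\rho)$ is an increasing bijection between dense subsets of $\mathbb R$. It extends to a homeomorphism $\chi$ satisfying
$$\chi(x+\pi)=\chi(x)+\pi,\qquad \chi(x+2\pi\operatorname{Re}\rho_3)=\chi(x)+2\pi\operatorname{Re}\tilde\rho_3.$$
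These two relations give different values for $\lim_{x\to\infty}\chi(x)/x$, a contradiction. ∎

## 2. Parabolic curves and their splitting

Let $f=\mathrm{id}+Q_\rho+O(\|z\|^3)$. Fix a characteristic direction $p$, and put $\gamma=\gamma_p$. In the coordinates (1.1), for $|w|$ large and $|u|\le3/2$, the map $f$ is given by
$$w_1=w+1+\frac{\Lambda(u)}{w}+O(w^{-2}),\qquad u_1=u+\frac{\gamma u}{w}+O(w^{-2}),\tag{2.1}$$
with $\Lambda$ holomorphic. For $R$ large put
$$\Omega^\pm=\{w\mid\pm\operatorname{Re}w+|\operatorname{Im}w|>R\},$$
and let $\mathbb D$ be the unit disc. On $\Omega^+$ we have $|\arg w|<3\pi/4$, and we use the principal branch of $w^\gamma$. If $w_0\in\Omega^+$, then as long as $|u_k|\le1$ the first equation in (2.1) gives
$$w_k\in\Omega^+,\qquad |w_k|\ge\tfrac14(|w_0|+k),\qquad w_k=w_0+k+O\bigl(\log(k+2)\bigr).\tag{2.2}$$

The next lemma is a form of the Écalle–Hakim theorem. We include a proof, based on the operator of [H1], because we need a large domain and the dependence on $f$.

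**Lemma 2.1:** *For $R$ large there is a holomorphic function $\sigma^+=O(1/w)$ on $\Omega^+$, depending holomorphically on $f$, with the following property: the forward orbit of a point of $\Omega^+\times\mathbb D$ stays in $\Omega^+\times\mathbb D$ if and only if $u=\sigma^+(w)$. Moreover, if $\xi^+=w^{-\gamma}(u-\sigma^+(w))$, then on $\Omega^+\times\mathbb D$*
$$\xi^+\circ f=(1+\varepsilon)\,\xi^+,\qquad \det\frac{\partial(w_1,u_1)}{\partial(w,u)}=\Bigl(\frac{w_1}{w}\Bigr)^{\gamma}\bigl(1+O(w^{-2})\bigr),\tag{2.3}$$
*where $\varepsilon=O(w^{-2})$ is holomorphic.*

*Proof:* Put $E(w,u)=u_1-(w_1/w)^\gamma u=O(w^{-2})$, and fix $w_0\in\Omega^+$. Given a sequence $\mathbf u=(u_k)$ in the open unit ball of $\ell^\infty$, define $w_{k+1}$ from $(w_k,u_k)$ by the first equation in (2.1), and set
$$(T\mathbf u)_k=-\sum_{j\ge k}w_k^{\gamma}\,w_{j+1}^{-\gamma}\,E(w_j,u_j).$$
By (2.2) and $\operatorname{Re}\gamma>0$, we have $|(T\mathbf u)_k|\le C/|w_k|\le1/2$.

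The Earle–Hamilton theorem [EH] says that a holomorphic map of the open unit ball of a Banach space into a smaller concentric ball has a unique fixed point, which attracts all orbits. So $T$ has a unique fixed point, and it depends holomorphically on $w_0$ and $f$. Summing the increments of $w_k^{-\gamma}u_k$ shows that $\mathbf u$ is fixed exactly when $(w_k,u_k)$ is an orbit of $f$. We can thus put $\sigma^+(w_0)=u_0$.

After increasing $R$ we also have $(\sigma^+)'=O(1/w)$. The function $u_1-\sigma^+(w_1)$ vanishes for $u=\sigma^+(w)$, and its derivative in $u$ is $1+\gamma/w+O(w^{-2})$. This gives the first formula in (2.3). The second follows from (2.1). ∎

Applying the lemma to $f^{-1}$, with $-w$ in place of $w$, we get $\sigma^-$ on $\Omega^-$ and $\xi^-=(-w)^{-\gamma}(u-\sigma^-(w))$.

**Definition 2.1:** The graphs $W^s_p$ of $\sigma^+$ and $W^u_p$ of $\sigma^-$ are the *attracting* and the *repelling parabolic curve* at $p$. The *splitting function* at $p$ is
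$$b_p(w)=w^{-\gamma}\bigl(\sigma^-(w)-\sigma^+(w)\bigr),\qquad\operatorname{Im}w>R+|\operatorname{Re}w|.$$

On this sector we have
$$\xi^+-e^{-i\pi\gamma}\xi^-=b_p(w).\tag{2.4}$$

**Lemma 2.2:** *If $b_p\not\equiv0$, there are an integer $k\ge1$ and $B\ne0$ such that*
$$b_p(w)=B\exp\bigl(2\pi ik(w-\Lambda(0)\log w)\bigr)\bigl(1+o(1)\bigr)\tag{2.5}$$
*as $\operatorname{Im}w\to+\infty$ with $\operatorname{Re}w$ bounded. Let $f_s$ be a holomorphic family through $f$, parametrized by a small disc. Then, outside a discrete set of values of $s$, the integer $k$ is constant, $B$ is holomorphic in $s$, and (2.5) holds locally uniformly in $s$.*

*Proof:* In the coordinate $w$, the map $f$ acts on $W^u_p$ as $g(w)=w+1+\Lambda(0)/w+O(w^{-2})$. As in one variable (see [M, §10]),
$$\zeta(w)=\lim_{j\to\infty}\bigl(g^{-j}(w)+j-\Lambda(0)\log g^{-j}(w)\bigr)=w-\Lambda(0)\log w+o(1)$$
is a Fatou coordinate. Its range contains a sector $\operatorname{Im}\zeta>h+2|\operatorname{Re}\zeta|$, on which we regard $b_p$ as a function of $\zeta$. Since $b_p=\xi^+$ on $W^u_p$, (2.3) gives
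$$b_p(\zeta+1)=e^{L(\zeta)}b_p(\zeta),$$
with $L=O(\zeta^{-2})$ holomorphic.

For $\zeta$ far inside the sector, put
$$\theta(\zeta)=\int\frac{L(t)\,dt}{1-e^{2\pi i(t-\zeta)}}.$$
The path goes straight from a fixed base point to $\zeta-1/2$, and then vertically to infinity. Along it the kernel is bounded, and it decays exponentially below $\zeta$. Hence $\theta=O(1/\zeta)$. The residue theorem gives $\theta(\zeta+1)=\theta(\zeta)-L(\zeta)$.

So $b_pe^{\theta}$ is 1-periodic, and it tends to $0$ as $\operatorname{Im}\zeta\to+\infty$. It is therefore a holomorphic function of $e^{2\pi i\zeta}$, and of $s$, vanishing for $e^{2\pi i\zeta}=0$. Its first Taylor coefficient that is not identically zero yields all the assertions. ∎

## 3. Orbits following a saddle connection

The arguments of this section are unchanged if $f$ is replaced by a convergent sequence of maps. So all limits will be locally uniform with respect to the parameters of a holomorphic family.

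Let $c^+(w)$ be the product of the factors $1+\varepsilon$ in (2.3) along the forward orbit of $(w,\sigma^+(w))$. It is holomorphic, does not vanish, and tends to $1$ at infinity. Define $c^-$ in the same way for $f^{-1}$, and put
$$\ell_n^\pm=n^{\gamma}c^\pm(w)\,\xi^\pm.$$

**Lemma 3.1:** *Let $z_n\in\Omega^+\times\mathbb D$ satisfy $\ell_n^+(z_n)\to\eta\ne0$. Assume that $w(z_n)$ either converges in $\Omega^+$, or tends to infinity and is $o(n)$. If $Z^+_p(\eta,\cdot)$ is defined on $(0,t_1]$, then*
$$n\,f^{\lfloor tn\rfloor}(z_n)\to Z_p^+(\eta,t)$$
*locally uniformly for $t\in(0,t_1]$, and $\|f^k(z_n)\|\le C/(|w(z_n)|+k)$ for $k\le t_1n$.*

*If $w(z_n)$ converges, then the Jacobian of $nf^{\lfloor tn\rfloor}$ at $z_n$ with respect to $(w,u)$, multiplied by $n^{1-\gamma}$, has a finite non-zero limit. The analogous statements hold for $f^{-1}$.*

*Proof:* Let $(w_k,u_k)$ be the orbit of $z_n$. As long as $|u_k|<1$, (2.2) and (2.3) show that $\xi^+$ changes by a bounded factor. Since $u_k=\sigma^+(w_k)+w_k^\gamma\xi^+$, the orbit stays in $\Omega^+\times\mathbb D$ for $k\le t_0n$, provided $t_0>0$ is small.

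Let $k=\lfloor tn\rfloor$ with $t\le t_0$. Then $w_k/n\to t$. Moreover, by dominated convergence, the product of the first $k$ factors $1+\varepsilon$, divided by $c^+(w_0)$, tends to $1$. Hence $u_k\to\eta t^\gamma$. Multiplication by $n$ acts as $(w,u)\mapsto(w/n,u)$, so this is the required convergence. In the same way, the second formula in (2.3) shows that the Jacobian of $nf^k$ is $n^{-1}(w_k/w_0)^\gamma$ times a factor with a non-zero limit.

For $t\ge t_0$, observe that $z\mapsto nf(z/n)=z+Q(z)/n+O(n^{-2})$ is an Euler scheme for $Q$. Its iterates converge to the flow of $Q$, together with their derivatives, near the compact arc $Z_p^+(\eta,[t_0,t_1])$. The bound on $\|f^k(z_n)\|$ follows from this and from (2.2). ∎

**Corollary 3.2:** *Let $e\colon p\to q$ be a saddle connection with labels $\alpha$ and $\beta$. Let $z_n(\eta)$ and $z_n'(\eta')$ be holomorphic discs in the charts of $p$ and $q$, defined near $\alpha$ and $\beta$. Assume that $\ell_n^+(z_n(\eta))\to\eta$ and $\ell^-_n(z'_n(\eta'))\to\eta'$ uniformly, and that $w$ behaves on the discs as in Lemma 3.1. Then for $n$ large the equation*
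$$f^{\lfloor n/2\rfloor}\bigl(z_n(\eta)\bigr)=f^{-\lceil n/2\rceil}\bigl(z_n'(\eta')\bigr)$$
*has a unique solution near $(\alpha,\beta)$, and this solution tends to $(\alpha,\beta)$. At the corresponding point, the image of the first disc under $f^n$ is transversal to the second disc.*

*Proof:* Multiplied by $n$, the equation converges to $Z_p^+(\eta,1/2)=Z_q^-(\eta',1/2)$. By Lemma 1.1, $(\alpha,\beta)$ is a non-degenerate solution of the latter. ∎

From now on we fix $r>0$ so small that $f$ and all nearby maps are injective on $\mathbb B_r$. Near a point $z^s$ of an attracting curve, and near a point $z^u$ of a repelling curve, we shall use the coordinates
$$(x,v)=\bigl(w-w(z^s),\,u-\sigma^+(w)\bigr),\qquad (y,v')=\bigl(w-w(z^u),\,u-\sigma^-(w)\bigr).$$
When $f$ is perturbed we keep the numbers $w(z^s)$ and $w(z^u)$ fixed.

**Definition 3.1:** A *homoclinic orbit of type $(p,q)$* is a two-sided orbit in $\mathbb B_r$ containing an *entry point* $z^u\in W^u_p$ and an *exit point* $z^s=f^k(z^u)\in W^s_q$, with $k\ge1$. Near $z^u$ write
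$$f^k(y,v')=\bigl(X(y,v'),V(y,v')\bigr).$$
The orbit is *transversal* if $V_y(0,0)\ne0$, and a *tangency* otherwise. A tangency is *quadratic* if $V_{yy}(0,0)\neq0$.

**Proposition 3.3:** *Assume that $b_p\not\equiv0$, that $b_q\not\equiv0$, and that there is a saddle connection $p\to q$. Then there is a transversal homoclinic orbit of type $(p,q)$.*

*Proof:* By (2.5) we can choose $w_n$, with bounded real part and imaginary part of order $\log n$, such that $n^{\gamma_p}b_p(w_n)\to\alpha$. Let $z_n(\eta)$ be the point of $W^u_p$ with
$$w=w_n+(2\pi ik)^{-1}\log(\eta/\alpha).$$
By (2.4) and (2.5), $\ell_n^+(z_n(\eta))\to\eta$. On $W^s_q$ we have $\xi^-=-e^{i\pi\gamma_q}b_q$, so we can construct $z_n'(\eta')\in W^s_q$ in the same way. Corollary 3.2 provides the orbit, and by Lemma 3.1 it lies in $\mathbb B_r$ for $n$ large. ∎

The next notion replaces the passage of an orbit close to a saddle.

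**Definition 3.2:** Let $z^s\in W^s_p$ have its forward orbit in $\mathbb B_r$, and let $z^u\in W^u_q$ have its backward orbit in $\mathbb B_r$. A *passage* from $z^s$ to $z^u$, with *exponents* $(\kappa,\kappa')$ and *coefficients* $(A,A')\in(\mathbb C^*)^2$, is a sequence of integers $N_n$ and of holomorphic functions $\varphi_n,\psi_n\to0$, defined on a fixed neighbourhood of $(0,0)$, such that:

(a) $f^{N_n}\bigl(x,\varphi_n(x,y)\bigr)=\bigl(y,\psi_n(x,y)\bigr)$;

(b) $n^{\kappa}\partial_y\varphi_n$ and $n^{\kappa'}\partial_x\psi_n$ converge uniformly, to functions with values $A$ and $A'$ at the origin;

(c) as $n\to\infty$ and $(x,y)\to0$, the intermediate iterates in (a) accumulate only at $O$, at the points $f^j(z^s)$ and $f^{-j}(z^u)$ with $j\ge1$, and on finitely many transversal homoclinic orbits.

If $f$ depends holomorphically on a parameter $t$ not affecting $Q$, we treat $t$ as a further variable of $\varphi_n$ and $\psi_n$, close to $0$.

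**Proposition 3.4:** *Given a saddle connection $p\to q$ and points $z^s$, $z^u$ as above, there are $A,A'\neq0$ with the following property. For every $\tau>0$ there is a passage from $z^s$ to $z^u$ with exponents $(1+\gamma_p,1+\gamma_q)$ and coefficients $(A\tau^{-1-\gamma_p},A'\tau^{-1-\gamma_q})$.*

*Proof:* It suffices to treat $\tau=1$, with $N_n=n$, and then to replace $n$ by $\lfloor\tau n\rfloor$. Apply Corollary 3.2 to the discs $x=\text{const}$ and $y=\text{const}$, parametrized by $\ell_n^+$ and $\ell_n^-$. This gives $\varphi_n$ and $\psi_n$ satisfying (a). Property (c) follows from the bound in Lemma 3.1.

Put $F=nf^{\lfloor n/2\rfloor}$ and $\tilde F=nf^{-\lceil n/2\rceil}$. Differentiating $F(x,\varphi_n)=\tilde F(y,\psi_n)$ we get
$$\partial_y\varphi_n=\frac{\det(\tilde F_y,\tilde F_{v'})}{\det(F_v,\tilde F_{v'})},\qquad \partial_x\psi_n=-\frac{\det(F_x,F_v)}{\det(F_v,\tilde F_{v'})}.$$
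By Lemma 3.1 and Cauchy's estimates, $n^{-\gamma_p}F_v$ and $n^{-\gamma_q}\tilde F_{v'}$ converge to non-zero multiples of the two vectors in Lemma 1.1. So the denominator is asymptotic to a non-zero multiple of $n^{\gamma_p+\gamma_q}$. Again by Lemma 3.1, the numerators are asymptotic to non-zero multiples of $n^{\gamma_q-1}$ and $n^{\gamma_p-1}$. This proves (b). ∎

**Lemma 3.5:** *Suppose that one passage ends at the entry point of a transversal homoclinic orbit, and that another starts at its exit point. Then they can be concatenated into a single passage. The exponents add. The coefficients multiply, up to non-zero factors depending only on the homoclinic orbit and on its entry and exit points.*

*Proof:* Let $(\varphi^1,\psi^1)$ and $(\varphi^2,\psi^2)$ be the two passages, and let $(X,V)$ be as in Definition 3.1. Given $x$ and $y$, we look for $\hat y$ such that
$$V\bigl(\hat y,\psi^1(x,\hat y)\bigr)=\varphi^2(\hat x,y),\qquad\text{where }\hat x=X\bigl(\hat y,\psi^1(x,\hat y)\bigr).$$
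This equation converges to $V(\hat y,0)=0$, so it has a unique small solution. Put $\varphi=\varphi^1(x,\hat y)$ and $\psi=\psi^2(\hat x,y)$. Properties (a) and (c) are clear. All derivatives of the $\varphi^i$ and $\psi^i$ tend to $0$, so implicit differentiation gives
$$\varphi_y=\frac{\varphi^1_y\,\varphi^2_y}{V_y+o(1)},\qquad \psi_x=-\psi^1_x\,\psi^2_x\;\frac{X_yV_{v'}-X_{v'}V_y}{V_y+o(1)}.$$
This proves (b). ∎

## 4. Homoclinic tangencies

We begin by showing that distinct homoclinic orbits can be perturbed independently.

**Lemma 4.1:** *Take $m$ distinct homoclinic orbits of $f$, with functions $V_1,\dots,V_m$ as in Definition 3.1. Then there is a finite-dimensional space of polynomial maps $P=O(\|z\|^3)$ with the following property. The map sending $P$ to the 2-jets at $y=0$ of $V_1(y,0),\dots,V_m(y,0)$, computed for $f+P$, is a submersion at $P=0$.*

*Proof:* Let $K$ be the union of the $m$ orbits and of a small closed ball centered at $O$ that contains none of the entry points. Being the union of a ball and a finite set, $K$ is polynomially convex.

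Near the entry and exit points, the parabolic curves are obtained by finitely many iterations from their parts inside the small ball. So, by Lemma 2.1, the jets are defined and holomorphic for small $P$ in the Banach space of bounded holomorphic maps $P=O(\|z\|^3)$ on any given neighbourhood of $K$.

Take $P$ arbitrary near the entry point of the $j$-th orbit, and zero near the rest of $K$. This changes neither the other functions $V_i$ nor the coordinates at the entry and exit points. The first variation of $V_j(y,0)$ is $d(v\circ f^{k-1})$ applied to the value of $P$ at the point $(y,0)$, and this can be any germ in $y$. Thus the differential is onto.

By the Oka–Weil theorem, these maps $P$ are uniform limits of polynomials near $K$. The terms of degree $\le2$ of the polynomials tend to zero, and can be dropped. So the differential is already onto on a finite-dimensional space of polynomials. ∎

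The main step is the following.

**Proposition 4.2:** *Let $f_s$ be a holomorphic family, defined for $s\in\mathbb C$ near $0$. Assume that:*

(i) *no splitting function of $f_0$ vanishes identically;*

(ii) *for $s=0$ there is an aligned pair $e\colon p\to q$, $e'\colon q\to p'$, and the zero $\omega_0(s)$ of (1.4) is not constant;*

(iii) *formula (2.5) holds for $b_q$ uniformly for $s$ near $0$, with $B(s)\neq0$.*

*Then for every small $s_0>0$ and every large $n$ there is $s$, with $|s|\le s_0$, such that $f_s$ has a tangency of type $(p_3,p_3)$. This orbit contains two points, $n$ iterates apart, whose distance from $O$ is bounded below independently of $n$.*

*Proof:* Let $\gamma=\gamma_q(s)$, and let $\tau$ and $M=M(\omega,s)$ be as in (1.4). We fix a small $t_0>0$, then $\delta\ll t_0$, and then $s_0$. For $|\omega|\le\delta$ and $|s|\le s_0$ we can assume that
$$|\omega_0(s)|\le\frac{\delta}{100},\qquad M=\mu(\omega,s)\bigl(\omega-\omega_0(s)\bigr),\qquad\Bigl|\frac{\mu(\omega,s)}{\mu(0,0)}-1\Bigr|\le\frac1{10}.\tag{4.1}$$

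*Step 1: a family of homoclinic orbits.* By Lemma 1.2 and Proposition 3.3, $f_0$ has transversal homoclinic orbits of types $(p_3,p)$ and $(p',p_3)$. They persist for $|s|\le s_0$.

The first gives a disc in a forward image of $W^u_{p_3}$ crossing $W^s_p$ transversally. On this disc $\ell_n^+$ is a coordinate, whose range contains any given bounded set once $n$ is large. The second gives a disc in a backward image of $W^s_{p_3}$, with coordinate $\ell_n^-$. Let $z_n(\omega,s)$ and $z_n'(\omega',s)$ be the points of these discs where
$$\ell_n^+=\alpha(e)(\tau-\omega)^{-\gamma_p},\qquad \ell_n^-=\beta(e')(1-\tau+\omega')^{-\gamma_{p'}}.$$

Put $k_1=\lfloor(\tau-t_0)n\rfloor$ and $k_2=n-\lfloor(1-\tau-t_0)n\rfloor$. We apply Lemma 3.1 together with (1.3), continued analytically in $T$. In the chart of $q$ we obtain
$$\begin{aligned}
w/n&\to\omega-t_0, & n^\gamma\xi^-&\to\beta(e)(\tau-\omega)^{-\gamma} &&\text{at }f_s^{k_1}(z_n),\\
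w/n&\to\omega'+t_0, & n^\gamma\xi^+&\to\alpha(e')(1-\tau+\omega')^{-\gamma} &&\text{at }f_s^{k_2-n}(z'_n).
\end{aligned}\tag{4.2}$$

Let $\Gamma_n$ be the compact set of triples $(\omega,\omega',s)$, with $|\omega|\le\delta$, $|\omega'|\le2\delta$ and $|s|\le s_0$, such that:

- $f_s^n(z_n)=z_n'$;
- for $k_1\le j\le k_2$ the point $f_s^j(z_n)=(w_j,u_j)$ lies in the chart of $q$, with $|w_j|\ge2R$ and $|u_j|\le3/4$;
- for some such $j$ we have $|\operatorname{Re}w_j|\le1$ and $\operatorname{Im}w_j\ge\sqrt{\log n}$.

We call an index $j$ as in the last condition a *summit*.

Apply (2.2) and (2.3) forward and backward from a summit. All the $|w_j|$ are then at least $\sqrt{\log n}/4$. Moreover, up to a factor $1+o(1)$, the function $\xi^-$ is constant before the summit and $\xi^+$ is constant after it. By (4.2) it follows that $|u_j|\le1/2$ throughout, if $t_0$ is small enough. It also follows that each point of $\Gamma_n$ gives a homoclinic orbit of type $(p_3,p_3)$ in $\mathbb B_r$.

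Using (2.4) as well, we get for any summit $j$, uniformly on $\Gamma_n$,
$$\omega'=\omega+o(1),\qquad \frac{\operatorname{Im}w_j}{n}=\operatorname{Im}\omega+o(1),\qquad\frac jn=\tau-\operatorname{Re}\omega+o(1),\tag{4.3}$$
$$M(\omega,s)=n^\gamma b_q(w_j)+o(1).\tag{4.4}$$
Since $M$ is bounded, (4.4) and (2.5) force $\operatorname{Im}w_j\ge c\log n$ for some $c>0$. If $|\operatorname{Re}w_j|=1$, an adjacent index is a summit with $|\operatorname{Re}w|<1$. So the inequalities imposed on $\omega'$ and on the orbit can all be taken strict. Where $|\omega|<\delta$, the set $\Gamma_n$ is therefore locally the full set of solutions of $f_s^n(z_n)=z'_n$ with $|s|\le s_0$.

Suppose, by contradiction, that for infinitely many $n$ all the orbits in $\Gamma_n$ are transversal. For these $n$, the projection of $\Gamma_n\cap\{|\omega|<\delta\}$ to the disc $|s|\le s_0$ is a local homeomorphism, with holomorphic local inverses.

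*Step 2: a point of $\Gamma_n$.* The function $\omega_0$ is open, so there is $s_+$ with $|s_+|<s_0$ and $\operatorname{Im}\omega_+>0$, where $\omega_+=\omega_0(s_+)$. For this parameter consider the integral curve $Z_p^+(\alpha(e)(\tau-\omega_+)^{-\gamma_p},t)$. It crosses the chart of $q$ along $w=t-\tau+\omega_+$, in the upper half-plane. There the equality $M(\omega_+,s_+)=0$ gives
$$u=\beta(e)(\tau-\omega_+)^{-\gamma}(-w)^\gamma=\alpha(e')(1-\tau+\omega_+)^{-\gamma}w^\gamma.$$
By (1.3), this curve is a saddle connection from $p$ to $p'$, with final label $\beta(e')(1-\tau+\omega_+)^{-\gamma_{p'}}$.

Corollary 3.2 and Lemma 3.1 now give a point of $\Gamma_n$ with $s=s_+$ and $\omega=\omega_+ +o(1)$. Let $\Gamma_n^0$ be its connected component in $\Gamma_n\cap\{|\omega|<\delta\}$.

*Step 3: for $n$ large, $|\omega|<3\delta/4$ on $\Gamma_n^0$.* Otherwise some path in $\Gamma_n^0$ crosses the region $\delta/4\le|\omega|\le3\delta/4$. Along this path $|M|$ is bounded below. So (4.4) and (2.5) give $\operatorname{Im}w_j=O(\log n)$, and then (4.3) gives $\operatorname{Im}\omega=o(1)$. Hence $\operatorname{Re}\omega$ keeps its sign along the path, and it varies by at least $\delta/2-o(1)$.

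By (4.1) and (4.4), the argument of $n^\gamma b_q(w_j)$ stays within $\pi/4$ of a constant, modulo $2\pi$. By (2.5) this argument is, up to $o(1)$ and modulo $2\pi$,
$$\Theta=\operatorname{Im}\gamma\,\log n+\arg B(s)+2\pi k\operatorname{Re}\bigl(w_j-j-\Lambda(0)\log w_j\bigr).$$
Here $\arg B$ is a continuous determination on the disc. For fixed $j$ the function $\Theta$ is continuous, and by (2.1) two summits of the same orbit give values of $\Theta$ differing by $o(1)$. So $\Theta$ varies by less than $\pi$ along the whole path.

On the other hand, by (4.3) the index $j$ varies by at least $\delta n/2-o(n)$, while all the other terms in $\Theta$ are $O(\log n)$. This is a contradiction.

*Step 4: conclusion.* By Step 3, $\Gamma_n^0$ is compact, and hence it is a connected covering of the disc. So it is a graph, on which $\omega$ is a holomorphic function $\omega_n(s)$ bounded by $\delta$.

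A subsequence of the $\omega_n$ converges on $|s|<s_0$ to a function $\omega_\infty$. We have $\operatorname{Im}\omega_\infty\ge0$ by (4.3), and $\omega_\infty(s_+)=\omega_+$. The minimum principle gives $\operatorname{Im}\omega_\infty>0$ everywhere.

Thus, for each $s$, the height $\operatorname{Im}w_j$ of the summit grows linearly with $n$, and $n^\gamma b_q(w_j)\to0$. By (4.4) we get $\omega_\infty=\omega_0$. This is impossible, because $\omega_0(0)=0$. ∎

**Definition 4.1:** We say that $f$ is *admissible* if none of its three splitting functions vanishes identically, and $\gamma_3-\gamma_1$ and $\gamma_3-\gamma_2$ are linearly independent over $\mathbb R$.

**Theorem 4.3:** *For every $m\ge0$ there are arbitrarily small polynomial perturbations of $f$, tangent to the identity, that are admissible and have $m$ distinct quadratic tangencies of type $(p_3,p_3)$ in $\mathbb B_r$.*

*Proof:* Each condition in Definition 4.1 persists under small perturbations. The condition on the $\gamma_j$ can be obtained by moving $\rho$. If $b_p\equiv0$, every point of $W^u_p$ with $\operatorname{Re}w=0$ and $\operatorname{Im}w$ large has a homoclinic orbit. By Lemma 4.1, a small perturbation makes $V(0,0)\neq0$ for this orbit, and then $b_p\not\equiv0$. This settles the case $m=0$.

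Assume now that $f$ is admissible and has $m$ quadratic tangencies. By Lemma 4.1 and the implicit function theorem, for $\tilde\rho$ near $\rho$ there is a holomorphic family
$$f+Q_{\tilde\rho}-Q_\rho+P_{\tilde\rho},\qquad P_\rho=0,$$
along which the 2-jets of the functions $V_j(y,0)$ are constant. So the $m$ tangencies persist in this family.

By Theorem 1.4, arbitrarily close to $\rho$ there is a parameter with a breakable aligned pair. Restrict the family to a complex line through this parameter on which $\omega_0$ is not constant. The set where $\omega_0$ is real has no isolated points. At each of its points the pair is aligned, with $\tau-\omega_0$ in place of $\tau$. By Lemma 2.2 we can center the line at such a point in such a way that hypothesis (iii) of Proposition 4.2 holds.

That proposition then provides a further tangency. For $n$ large it differs from the previous ones, because these leave a given neighbourhood of $O$ only during a bounded interval of time. Finally we apply Lemma 4.1 to all $m+1$ orbits. This lets us make the new $V_{yy}(0,0)$ non-zero while keeping all the other coefficients of the 2-jets fixed. ∎

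## 5. Renormalization

We first show that the coefficients of a passage can be chosen freely.

**Lemma 5.1:** *Let $f$ be admissible, and put $\kappa=5+\gamma_1+\gamma_2+3\gamma_3$. Let $z^s\in W^s_{p_3}$ and $z^u\in W^u_{p_3}$ be as in Definition 3.2. Then for all $A,A'\in\mathbb C^*$ there is a passage from $z^s$ to $z^u$ with exponents $(\kappa,\kappa)$ and coefficients $(A,A')$.*

*Proof:* Use Proposition 3.4, with parameters $\tau_1,\dots,\tau_5$, along the five saddle connections
$$p_3\to p_1,\quad p_3\to p_2,\quad p_3\to p_3,\quad p_1\to p_3,\quad p_2\to p_3$$
given by Lemma 1.2. Concatenate the resulting passages by Lemma 3.5, through transversal homoclinic orbits of types $(p_1,p_3)$, $(p_2,p_3)$, $(p_3,p_1)$ and $(p_3,p_2)$. These orbits exist by Proposition 3.3.

Both exponents are equal to $\kappa$. If we choose $\tau_3$ so that $\tau_1\cdots\tau_5=1$, the coefficients are
$$A_0\,\tau_4^{\gamma_3-\gamma_1}\tau_5^{\gamma_3-\gamma_2}\qquad\text{and}\qquad A_0'\,\tau_1^{\gamma_3-\gamma_1}\tau_2^{\gamma_3-\gamma_2},$$
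with $A_0,A_0'\ne0$ independent of the $\tau_i$. By admissibility they take all non-zero values, independently of each other. ∎

**Proposition 5.2:** *Let $f$ be admissible, with $m$ distinct quadratic tangencies of type $(p_3,p_3)$ in $\mathbb B_r$. Let $G=H_m\circ\dots\circ H_1$, where*
$$H_j(Y,Y')=(Y',\,a_jY'^2+c_j+d_jY),\qquad a_j,d_j\ne0.\tag{5.1}$$
*Then on any closed ball $G$ is the uniform limit of renormalizations in $\mathbb B_r$ of polynomial perturbations $f_n\to f$ with the same quadratic part as $f$.*

*Proof:* Indices of tangencies are taken modulo $m$. Let $(X_j,V_j)$ describe the $j$-th tangency, and put
$$\theta_j=\partial_yX_j(0,0),\qquad\mu_j=\partial_{v'}V_j(0,0),\qquad\nu_j=\tfrac12\partial_y^2V_j(0,0).$$
These numbers are not zero, because $\theta_j\mu_j$ is the Jacobian and the tangency is quadratic.

By Lemma 4.1 there is a linear family $f_t$ of polynomial perturbations, with $t\in\mathbb C^m$, such that $\partial V_j(0,0)/\partial t_i=\delta_{ij}$ at $t=0$. By Lemma 5.1 there is a passage $(\varphi_j,\psi_j)$ from the exit point of the $j$-th tangency to the entry point of the next one, with exponents $(\kappa,\kappa)$ and coefficients $(A_j,A_j')$ given by
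$$A_j=\frac{\nu_j}{a_j},\qquad A'_{j-1}=\frac{A_jd_j}{\mu_j\theta_{j-1}}.$$
We omit the dependence on $n$ and $t$ from the notation, and put $\lambda=n^{-\kappa}$, which tends to $0$.

Consider the following functions of the independent variables $x_{j-1}$, $y_j$, $y_{j+1}$ and $t$:
$$\hat X_j=X_j\bigl(y_j,\psi_{j-1}(x_{j-1},y_j)\bigr),\qquad E_j=V_j\bigl(y_j,\psi_{j-1}(x_{j-1},y_j)\bigr)-\varphi_j(\hat X_j,y_{j+1}).$$
If $x_j=\hat X_j$ and $E_j=0$, then the $j$-th tangency followed by the $j$-th passage sends
$$\bigl(y_j,\psi_{j-1}(x_{j-1},y_j)\bigr)\quad\text{to}\quad\bigl(y_{j+1},\psi_j(x_j,y_{j+1})\bigr).$$

To choose the center of the rescaling, consider the cyclic system of $3m$ equations
$$x_j=\hat X_j,\qquad E_j=0,\qquad \partial E_j/\partial y_j=0$$
in the unknowns $(x,y,t)$. As $n\to\infty$ it converges to
$$x_j=X_j(y_j,0),\qquad V_j(y_j,0)=0,\qquad \partial_yV_j(y_j,0)=0,$$
which has a non-degenerate solution at the origin. So the system has a solution $(x^*,y^*,t^*)$ tending to $0$. We set
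$$x_j=x_j^*+\lambda\theta_jU_j,\qquad y_j=y_j^*+\lambda Y_j,\qquad t_j=t_j^*+\lambda^2A_jc_j,$$
and let $f_n=f_t$ for this value of $t$. From here on the variables $U_j$ and $Y_j$ are not required to be periodic in $j$.

At points tending to the origin we have
$$\partial_{y_j}^2E_j=2\nu_j+o(1),\qquad\partial_{t_i}E_j=\delta_{ij}+o(1),$$
$$\partial_{x_{j-1}}E_j=\lambda\bigl(\mu_jA'_{j-1}+o(1)\bigr),\qquad\partial_{y_{j+1}}E_j=-\lambda\bigl(A_j+o(1)\bigr).$$
Moreover, $E_j$ and $\partial_{y_j}E_j$ vanish at the center. Changing first $y_j$, and then the other variables one at a time, we obtain
$$\lambda^{-2}E_j\to A_j\bigl(a_jY_j^2+c_j+d_jU_{j-1}-Y_{j+1}\bigr)$$
locally uniformly in the rescaled variables. Similarly, the equation $x_j=\hat X_j$ becomes $U_j=Y_j+o(1)$. Hence on any bounded set these equations define, for $n$ large, a holomorphic map $(U_{j-1},Y_j)\mapsto(U_j,Y_{j+1})$ converging to $H_j$.

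Let $\Psi_n(U_0,Y_1)$ be the point with coordinates $(y_1,\psi_0(x_0,y_1))$ near the entry point of the first tangency. The derivative of its second coordinate with respect to $U_0$ is $\lambda^2(\theta_mA_m'+o(1))$. So $\Psi_n$ is injective on any given ball for $n$ large. By what we have proved, an iterate $f_n^N$ satisfies $f_n^N\circ\Psi_n=\Psi_n\circ G_n$, with $G_n\to G$ locally uniformly.

Finally, the image under $\Psi_n$ of any ball shrinks to the entry point of the first tangency. The tangencies are distinct from each other and from the transversal orbits. So, by Definition 3.2(c), the intermediate iterates stay in $\mathbb B_r$ and away from that point. Thus $G_n$ is a renormalization. ∎

The last lemma is a holomorphic analogue of the approximation theorem in [T1]. It follows from the Andersén–Lempert theory.

**Lemma 5.3:** *Every holomorphic automorphism of $\mathbb C^2$ with constant Jacobian is a locally uniform limit of maps conjugate, by translations, to compositions of maps of the form (5.1).*

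*Proof:* Consider the compositions of maps $(Y,Y')\mapsto(Y',q_j(Y')+d_jY)$ with $\deg q_j=2$ and $d_j\ne0$, and let $\mathcal S$ be their closure. Such a composition is described by the recurrence $Y_{j+1}=q_j(Y_j)+d_jY_{j-1}$. Translating each $Y_j$ by the critical point of $q_j$, with indices modulo $m$, puts it in the required form. So it suffices to show that $\mathcal S$ contains all automorphisms with constant Jacobian.

The set $\mathcal S$ is a closed semigroup, and it also contains the maps above with $\deg q_j<2$. Hence it contains the exchange of the coordinates, the maps $(dY,Y')$, and the shears $(Y+q(Y'),Y')$ with $\deg q\le2$. It therefore contains the affine group, and the flows of the Hamiltonians $L^k$ with $L$ a linear form and $k\le3$.

These Hamiltonians span all polynomials of degree $\le3$, modulo constants. Under the Poisson bracket they generate all polynomials. Indeed, the homogeneous polynomials of each degree form an irreducible module over the quadratic ones, and $\{Y^3,Y'^k\}$ is non-zero of degree $k+1$.

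The flow of a complete field in the Lie algebra generated by given complete fields is a locally uniform limit of compositions of their flows (see [F, Section 4.8]). So $\mathcal S$ contains all polynomial shears, and hence all shears. By Andersén's theorem [An], compositions of shears are dense among the automorphisms with Jacobian $1$. Composing with a linear map we are done. ∎

*Proof of Theorem 0.1:* Let $g$ be an automorphism with constant Jacobian, and let $k\ge1$. Let $\mathcal U(g,k)$ be the set of $f\in\mathcal W$ having a renormalization $G$ in $\mathbb B_{1/k}$, defined on $\overline{\mathbb B}_k$, with $\sup\|G-g\|<1/k$. For fixed $\Psi$ and $N$ these conditions are open in $f$, so $\mathcal U(g,k)$ is open.

It is also dense. Take $f\in\mathcal W$, make the linear change of coordinates of Section 1, and choose $r$ small. By Lemma 5.3, $g$ is approximated by a composition of $m$ maps of the form (5.1), up to a translation that can be absorbed in $\Psi$. By Theorem 4.3, a small perturbation of $f$ is admissible and has $m$ quadratic tangencies in $\mathbb B_r$. By Proposition 5.2, a further small perturbation belongs to $\mathcal U(g,k)$.

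Now intersect the sets $\mathcal U(g,k)$ over all $k$ and over a countable dense set of automorphisms $g$ with constant Jacobian. By Baire's theorem we obtain a dense $G_\delta$ set, and it consists of universal maps. ∎

*Proof of Corollary 0.2:* (i) Approximate a diagonal linear map whose eigenvalues are different from $0$ and $1$. A sufficiently close renormalization has a fixed point with nearly the same eigenvalues. Its image under $\Psi$ is a periodic point of exact period $N$, with orbit in $U\setminus\{O\}$.

(ii) Suppose that such a conjugacy exists. An attracting cycle close to $O$ gives a point that is isolated among the fixed points of the time-$N$ map of the field. The flow preserves this set of fixed points, so the point is stationary. Then $f$ has fixed points accumulating at $O$. This is impossible, because $Q$ vanishes only at $O$. ∎

**Remark 5.1:** All our perturbations are polynomial, and each step takes place in a finite-dimensional space. So Theorem 0.1 also holds for entire maps, with the topology of locally uniform convergence.

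**Remark 5.2:** Genericity here is in the sense of Baire, and we do not know whether universality is also typical in a measure-theoretic sense. We also do not know whether automorphisms with non-constant Jacobian can be approximated, since the rescaling in Proposition 5.2 always makes the Jacobian constant in the limit.
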